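\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parit}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{Nonlinear groups in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the fundamental group of a closed Riemannian manifold of negative
sectional curvature need not be linear.
To this end, we remove the holonomy of closed geodesics in two quaternionic
hyperbolic manifolds, glue the manifolds along these geodesics, and embed the
result in a closed negatively curved manifold of dimension $9$.
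\end{abstract}

\section{Introduction}

A group is called \emph{linear} if it embeds in $\GL_d(k)$ for some $d$ and some
field~$k$. The classical closed manifolds of negative curvature are locally
symmetric, and their fundamental groups are linear by construction.
It is natural to ask whether the sign of the curvature alone forces linearity.

Here is some evidence for a positive answer.
\emph{In dimensions $2$ and $3$, the fundamental group of every closed negatively
curved manifold is linear}; this follows from uniformization and geometrization.
In higher dimensions there are the branched covers of arithmetic manifolds found
by Mikhael Gromov and William Thurston \cite{GT}, and the manifolds produced by
the Riemannian hyperbolization of Pedro Ontaneda \cite{ontaneda}.
\emph{In both families the fundamental groups are virtually special, and
therefore linear} \cite{giralt,agol,LR}.
For some other examples, such as the K\"ahler surfaces of \cite{MS}, linearity
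seems to be undecided.

The situation is different if one gives up the Riemannian metric.
Michael Kapovich showed that \emph{there are nonlinear word hyperbolic groups}
\cite{kapovich}. Richard Canary, Matthew Stover, and Konstantinos Tsouvkas
obtained simpler examples as amalgams and HNN extensions of superrigid lattices
of rank one \cite{CST}. By relative hyperbolization, such groups embed in
hyperbolic fundamental groups of closed aspherical manifolds
\cite{belegradek-rel}. However, this procedure does not supply a Riemannian
metric of negative curvature, and, as far as we know, the Riemannian question has
remained open. Our main result answers it.

\begin{theorem}\label{thm:main}
There is a closed $9$-dimensional Riemannian manifold of negative sectional
curvature whose fundamental group is not linear over any field.
\end{theorem}

In the example, the fundamental group contains an amalgam of two lattices in
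$\Sp(2,1)$ over a cyclic subgroup. A generator of this subgroup has infinite
order, but its image under any linear representation has finite order.
The appendix extends the theorem to all dimensions $n\ge 9$ and to
representations over commutative rings.
Dimensions $4$ to $8$ remain open, and we do not know whether our groups are
residually finite.

The nonlinearity of the amalgam is proved by the method of \cite{CST}, and the
last step of the construction uses a theorem of Ontaneda, quoted in
Section~\ref{sec:closed}. The new ingredient, which connects the two, is the
following Riemannian gluing statement.

\begin{proposition}\label{prop:glue}
Let $Q_1,Q_2$ be closed orientable negatively curved manifolds of dimension
$n\ge 3$, and let $c_i\subset Q_i$ be simple closed geodesics.
Then the amalgam of $\pi_1Q_1$ and $\pi_1Q_2$ that identifies $[c_1]$ with
$[c_2]$ is the fundamental group of a compact negatively curved
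$(n+1)$-manifold with strictly convex boundary.
\end{proposition}

For singular spaces, the analogous statement is a consequence of Reshetnyak's
gluing theorem: rescale $Q_2$ and identify the two geodesics; see \cite{brown}
for more general results of this kind.
In a smooth manifold, the two geodesics have to share a tubular neighborhood.
So their normal holonomies have to match, and the proposition assumes nothing
about them.

We overcome this with an idea of Alexander Lytchak and Anton Petrunin \cite{LP}.
In their counterexample on cyclic projections, a solid torus twisted by an
arbitrary angle is placed in a Hadamard space, and the only price is a cone angle
slightly larger than $2\pi$.
We prove a smooth local version of this principle: an arbitrarily small excess
of angle around a closed geodesic pays for removing its holonomy.
Once the tubes agree, the two manifolds branch off from a common tube like two
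legs of a tripod, and one extra dimension suffices to smooth the branching.
A related way of absorbing holonomy by negative curvature was used for vector
bundles in \cite{anderson}.

All manifolds below are smooth and connected.
\emph{Negatively curved} refers to sectional curvature, and \emph{strictly
convex} means that the second fundamental form is positive definite.
We use the curvature formulas for warped products \cite{BO} without further
comment.

\section{A twisted tube}\label{sec:tube}

Let $\ell>0$, and let $A$ be a skew-symmetric $(n-1)\times(n-1)$-matrix.
On $(\RR/\ell\ZZ)\times\RR^{n-1}$, with coordinates $(s,\xi)$, write
$\xi=\rho\,\theta$, where $\rho\ge0$ and $|\theta|=1$. Set
\[
g_A=\cosh^2\!\rho\;ds^2+d\rho^2+\sinh^2\!\rho\;|d\theta+A\theta\,ds|^2 .
\]
The substitution $\theta\mapsto e^{sA}\theta$ shows that $g_A$ has constant
curvature $-1$. The axis $\rho=0$ is a closed geodesic with normal holonomy
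$e^{-\ell A}$. For $A=0$, a set $\{\rho<r\}$ with this metric will be called a
\emph{standard tube of length~$\ell$}.

\begin{lemma}\label{lem:tube}
Let $c$ be a simple closed geodesic of length $\ell$ in an orientable negatively
curved manifold of dimension $n\ge3$.
The metric can be changed in an arbitrarily small neighborhood of $c$ so that it
stays negatively curved and $c$ becomes the axis of a standard tube of
length~$\ell$.
\end{lemma}

\parit{Proof.}
Fix a smooth function $\chi_0\colon\RR\to[0,1]$ that equals $1$ on
$(-\infty,-2]$ and $0$ on $[-1,\infty)$.
For large $T$, set $\chi(\rho)=\chi_0(\tfrac1T\log\rho)$.
This function is locally constant outside the \emph{transition zone}
$e^{-2T}\le\rho\le e^{-T}$, and
\begin{equation}\label{eq:chi}
|\chi'|\le \frac{C}{T\rho},\qquad |\chi''|\le\frac{C}{T\rho^2}.
\end{equation}
Constants in this proof do not depend on $T$ or $\rho$.

\parit{Step 1: constant curvature.}
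This is a standard cut-off argument; compare \cite{BH}.
The normal holonomy of $c$ lies in $\operatorname{SO}(n-1)$, so it is an
exponential. Hence $c$ has a periodic orthonormal normal frame in which the
connection is given by a constant skew-symmetric matrix $A$.
In the corresponding Fermi coordinates, the original metric is
\[
g=ds^2+|d\xi+A\xi\,ds|^2+O(\rho^2).
\]
Thus $g_A-g$ vanishes on the axis together with its first derivatives.

Consider the metric $g+\chi\,(g_A-g)$.
Its $1$-jet differs from those of $g$ and $g_A$ by $O(\rho)$.
By \eqref{eq:chi}, its second derivatives are
$(1-\chi)\,\partial^2g+\chi\,\partial^2g_A+O(\tfrac1T)$.
For a fixed $1$-jet, the curvature tensor is an affine function of the second
derivatives. Therefore, in the transition zone, the new curvature tensor differs
by $O(\tfrac1T)$ from a convex combination of the curvature tensors of $g$ and
$g_A$. For large $T$, the new metric is negatively curved.

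So we may assume that $g=g_A$ on $\{\rho\le r\}$ for some $r>0$.
From now on $r$ is fixed, and $T$ is a new large parameter.

\parit{Step 2: excess of angle.}
Choose a smooth function $G$ on $[0,r]$ such that $G(0)=G'(0)=0$ and
\[
0\le G''\le T^{-3/2}/\rho,
\]
where the right inequality is an equality on $[e^{-3T},e^{-T}]$, and $G''=0$
outside $[e^{-4T},e^{1-T}]$.
Then $0\le G'\le 4T^{-1/2}$ everywhere, and $G'\ge T^{-1/2}$ in the transition
zone. Set $F=\sinh+\beta G$, where $\beta$ is a fixed cut-off function that
equals $1$ on $[0,\tfrac r2]$ and $0$ near $r$.

The metric
\[
\bar g=\cosh^2\!\rho\;ds^2+d\rho^2+F^2|d\theta|^2
\]
has diagonal curvature operator, with eigenvalues
\[
-1,\qquad -\tanh\rho\cdot\frac{F'}{F},\qquad -\frac{F''}{F},\qquad
\frac{1-(F')^2}{F^2}.
\]
The last two correspond to planes tangent to the slices $s=\mathrm{const}$.
All four are negative for $\rho\le\tfrac r2$.
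For $\tfrac r2\le\rho\le r$, they tend to $-1$ as $T\to\infty$.
So $\bar g$ is negatively curved.

We need a better estimate in the transition zone.
There, $F/\rho$ and $F'$ tend uniformly to $1$, and
\[
F''\ge\rho+T^{-3/2}/\rho,\qquad (F')^2-1\ge\rho^2+T^{-3/2}.
\]
Let $e$ be the unit vector in the direction of $\partial_s$.
Every tangent plane has an orthonormal basis $ae+U,\ V$, where $U$ and $V$ are
tangent to the slice. For large $T$, the curvature of this plane satisfies
\begin{equation}\label{eq:Kbar}
\bar K\le-\frac12-\frac12\,T^{-3/2}\,\frac{|U|^2}{\rho^2}.
\end{equation}

\parit{Step 3: twisting.}
Set $\tau=1-\chi$ and
\[
\tilde g=\cosh^2\!\rho\;ds^2+d\rho^2+F^2|d\theta+\tau A\theta\,ds|^2 .
\]
This metric equals $g_A$ near $\rho=r$, and it is standard near the axis.
Where $\tau$ is constant, it is locally isometric to $\bar g$.
It remains to estimate its curvature at a point $p$ of the transition zone.

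Let $\tau_0$ be the value of $\tau$ at $p$.
After the substitution $\theta\mapsto e^{\tau_0sA}\theta$, we have
$\tilde g=\bar g+b_1+b_2$, where
\[
b_1=2(\tau-\tau_0)F^2\langle A\theta,d\theta\rangle\,ds,
\qquad
b_2=(\tau-\tau_0)^2F^2|A\theta|^2ds^2 .
\]
With respect to $\bar g$, the tensor $F^2\langle A\theta,d\theta\rangle\,ds$ is
$O(\rho)$, and its covariant derivative is bounded.
Hence \eqref{eq:chi} gives, at $p$,
\[
b_1=b_2=0,\quad \nabla b_2=0,\quad
|\nabla b_1|\le\frac CT,\quad
|\nabla^2b_1|\le\frac C{T\rho},\quad
|\nabla^2b_2|\le\frac C{T^2}.
\]
It follows that the curvature tensors at $p$ are related by
\[
\tilde R=\bar R+L+O(T^{-2}),
\]
where $L$ is an algebraic curvature tensor that depends linearly on
$\nabla^2b_1$. In particular, $|L|\le C/(T\rho)$.

The reflection in the slice through $p$ preserves $\bar g$ and changes the sign
of $b_1$. So it changes the sign of $L$, and therefore
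\[
L(e,V,V,e)=L(U,V,V,U)=0 .
\]
Thus $L$ contributes only $2a\,L(e,V,V,U)$ to the curvature of our plane.
Setting $z=|U|/\rho$ and applying \eqref{eq:Kbar}, we get
\[
\tilde K\le-\frac12-\frac{z^2}{2T^{3/2}}+\frac{Cz}{T}+\frac{C}{T^2}
\le-\frac12+\frac{C^2}{2T^{1/2}}+\frac C{T^2}.
\]
The right-hand side is negative for large $T$.
\qed

\section{Two manifolds and a tripod}\label{sec:tripod}

\parit{Proof of \ref{prop:glue}.}
Rescale $Q_2$ so that $c_1$ and $c_2$ have the same length, and apply
Lemma~\ref{lem:tube} to both manifolds.
Now $Q_1$ and $Q_2$ contain the same standard tube $\{\rho<3r\}$ for some $r>0$.
We identify the two copies so that the orientations of $c_1$ and $c_2$ agree,
and write $g$ for the metric of either manifold.

Set $u=\rho-2r$ and $D=\{u\le0\}$.
The \emph{shell} $\{|u|<r\}$ is the product of an interval with
$S=\mathbb S^1\times\mathbb S^{n-2}$. Its metric has the form $du^2+h_u$, where
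the derivative $\partial_uh_u$ is positive definite.

For later use, we allow the extra dimension to be twisted.
Let $L_i$ be a real line bundle over $Q_i$ that is trivial over the tube;
for the proposition itself, one may take trivial bundles.
Let $\lambda$ be large, and set $\eps=\lambda^{-4}$.
Denote by $E_i\subset L_i$ the bundle of intervals $|y|\le\eps$, with the metric
\[
g'=dy^2+\cosh^2\!y\cdot g .
\]
This metric is negatively curved.
We will join the parts of $E_1$ and $E_2$ that lie outside the tube to one copy
of their common inner part.

\parit{The branching block.}
Let $P$ be the $(u,x)$-plane with the metric
$du^2+\lambda^{-2}e^{2\lambda u}dx^2$.
It is a hyperbolic plane of curvature $-\lambda^2$, and $u$ is a Busemann
function on it. On $\{|u|<r\}\times S\subset P\times S$, consider the metric
\[
g''=du^2+\lambda^{-2}e^{2\lambda u}dx^2+h_u .
\]
It is the warped product of the shell and a line, with warping function
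$f=e^{\lambda u}/\lambda$. The shell has curvature $-1$, and
\[
\tfrac1f\Hess f=\lambda\Hess u+\lambda^2du^2\ge g
\]
for large $\lambda$. Hence the curvature of $g''$ is at most $-1$.

Let $\gamma$ be a curve in $P$ with unit normal $\nu$.
The second fundamental form of $\gamma\times S$ is the direct sum of the
geodesic curvature of $\gamma$ and
$\tfrac12\langle\nabla u,\nu\rangle\,\partial_uh_u$.
Therefore, a domain in $P$ yields a domain with strictly convex boundary in the
block provided that
\begin{equation}\label{eq:convex}
\text{its boundary is strictly convex, and }\langle\nabla u,\nu\rangle>0
\text{ for the outer normal }\nu .
\end{equation}

Let $\Delta\subset P$ be the ideal triangle that has the geodesics $x=0$ and
$x=1$ as two of its sides.
One of its cusps goes to $u=-\infty$, and the other two go to $u=+\infty$.
The $\eps$-neighborhood $\Delta_\eps$ of $\Delta$ is bounded by three
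equidistant curves with geodesic curvature $\lambda\tanh(\lambda\eps)$.
On the sides of $\Delta$, we have $\langle\nabla u,\nu\rangle\ge0$.
Along any unit-speed geodesic, $\ddot u=\lambda(1-\dot u^2)$.
Hence $\langle\nabla u,\nu\rangle\ge\tanh(\lambda\eps)$ on
$\partial\Delta_\eps$.
Thus $\Delta_\eps$ satisfies both conditions in \eqref{eq:convex}, with a margin
of at least $\lambda^{-4}$.

Away from $u=0$, the domain $\Delta_\eps$ consists of three \emph{legs}.
The inner leg, where $u<0$, follows the geodesic $x=0$.
The two outer legs, where $u>0$, follow the geodesics $x=0$ and $x=1$.
On the leg that follows $x=x_0$, we use Fermi coordinates $(\sigma,y)$ about this
geodesic; they are given by
\[
x-x_0=e^{-\lambda\sigma}\tanh(\lambda y),\qquad
u=\sigma+\tfrac1\lambda\log\cosh(\lambda y).
\]
The two sides of a cusp approach each other at the rate $e^{-\lambda|\sigma|}$.
So, over the interval $\tfrac r4\le|\sigma|\le\tfrac r2$, the leg is bounded by
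two graphs
\[
y=\pm\eps+O(e^{-\lambda r/5}),
\]
and the same bound holds for the first two derivatives of the error terms.

Remove these error terms with a cut-off function on that interval, and end the
legs at $|\sigma|=\tfrac34r$.
We obtain a thick tripod $\Delta'\subset P$ whose legs are exactly the strips
$|y|\le\eps$ for $|\sigma|\ge\tfrac r2$.
The change is exponentially small in $\lambda$, so the three boundary curves of
$\Delta'$ still satisfy \eqref{eq:convex}.

\parit{Attaching the legs.}
Consider the part $\tfrac r2<|\sigma|<\tfrac34r$ of a leg of $\Delta'\times S$.
Regarding $\sigma$ as the coordinate $u$ in the shell, we identify this part with
the product of a piece of the shell and $[-\eps,\eps]$.
By means of these identifications, attach
\begin{itemize}
\item to the inner leg, the product $\{u<-\tfrac r2\}\times[-\eps,\eps]$, where
$\{u<-\tfrac r2\}$ is the smaller solid tube;
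\item to the two outer legs, the parts of $E_1$ and $E_2$ that lie over the
complement of the solid tube $\{u\le\tfrac r2\}$.
\end{itemize}
Denote the resulting compact manifold by $W$.

Each overlap carries two metrics: $g'$ and
\[
g''=dy^2+\cosh^2(\lambda y)\,d\sigma^2+
h_{\sigma+\frac1\lambda\log\cosh(\lambda y)} .
\]
Both have the form $dy^2+g+O(y^2)$, so they have the same $1$-jet along $y=0$.
Pass from one to the other by the metric $\varphi g''+(1-\varphi)g'$, where
$\varphi(\sigma)$ is a fixed cut-off function.
Along $y=0$, its curvature tensor is the corresponding convex combination of
the two curvature tensors. So its sectional curvature there is at most $-1$.
For $|y|\le\tfrac1\lambda$, the derivatives of order $j\le3$ of its coefficients
are $O(\lambda^j)$. Hence, for $|y|\le\eps$, its sectional curvature is at most
\[
-1+O(\lambda^3\eps)<0 .
\]

We have obtained a negatively curved metric on $W$.
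In the overlaps and in the attached pieces, $|y|$ is the distance to the totally
geodesic hypersurface $y=0$.
Since the curvature is negative, the boundary $y=\pm\eps$ is strictly convex
there. On the rest of $W$, the boundary is strictly convex by \eqref{eq:convex}.

Topologically, $W$ is obtained from $E_1$ and $E_2$ by identifying a copy of $D$
in $\partial E_1$ with a copy of $D$ in $\partial E_2$.
By van Kampen's theorem, $\pi_1W$ is the required amalgam.
\qed

\medskip

Let us record two features of $W$.
First, the sheet $x=0$ extends to an embedded copy of $Q_1$ with normal bundle
$L_1$. Second, $\partial W$ is the union of
$\partial E_1\setminus\operatorname{int}D$ and
$\partial E_2\setminus\operatorname{int}D$ along $\partial D=S$.

Suppose that $n\ge4$ and both bundles $L_i$ are nontrivial.
Then $\partial E_i$ is a connected double cover of $Q_i$.
Removing a tube around a circle does not change its fundamental group, and
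$\pi_1S=\ZZ$. Consequently, $\partial W$ is connected, and
\begin{equation}\label{eq:boundary}
\pi_1\partial W=\pi_1\partial E_1*_{\ZZ}\pi_1\partial E_2 .
\end{equation}
Here $\ZZ$ is generated by a simple closed geodesic in each factor, so it is a
maximal cyclic subgroup of each factor.

\section{Two closed geodesics}\label{sec:groups}

The group $\Sp(2,1)$ acts on the quaternionic hyperbolic plane, which has real
dimension $8$; we normalize its curvature to lie in $[-4,-1]$.
Denote by $\ell(a)$ the translation length of an element $a$.
Every nontrivial element $a$ of a torsion-free cocompact lattice is conjugate to
$m\exp(\ell(a)H)$. Here $m$ lies in a compact subgroup that centralizes $H$, and
$H$ is the standard diagonalizable element of a subalgebra
$\mathfrak{su}(1,1)\cong\mathfrak{sl}_2(\RR)$.
In particular, $H$ is diagonalizable with integer eigenvalues in every
finite-dimensional representation.

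\begin{lemma}\label{lem:pair}
There are torsion-free cocompact lattices $\Gamma_1,\Gamma_2\subset\Sp(2,1)$ and
elements $a_i\in\Gamma_i$ such that
\begin{enumerate}
\item[(a)] the ratio $\ell(a_1)/\ell(a_2)$ is irrational;
\item[(b)] each $a_i$ represents a simple closed geodesic in the quotient by
$\Gamma_i$;
\item[(c)] each $a_i$ lies in a subgroup of index $2$ in $\Gamma_i$.
\end{enumerate}
\end{lemma}

\parit{Proof.}
Let $\mathcal O$ be the ring of quaternions with coefficients in $\ZZ[\sqrt2]$.
The automorphisms of the $\mathcal O$-module $\mathcal O^3$ that preserve the
form $|x|^2+|y|^2-\sqrt2\,|z|^2$ make up a cocompact lattice in $\Sp(2,1)$; see
\cite{borel}. This lattice acts faithfully on $\mathcal O^3\cong\ZZ^{24}$.
Let $\Gamma$ be its congruence subgroup of level $4$.
It is torsion-free, and it is residually a finite $2$-group.

For $a\in\Gamma$, the corresponding integer matrix has an eigenvalue $\mu$ with
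$|\mu|=e^{\ell(a)}$. So $e^{2\ell(a)}=\mu\bar\mu$ is an algebraic number of
degree at most $24^2$.

Assume that all translation lengths in $\Gamma$ are rational multiples of one of
them, say $\ell_0>0$, and set $\alpha=e^{2\ell_0}$.
If $\ell(a)=\tfrac pq\ell_0$ with $p,q$ coprime, then $\alpha^{1/q}$ is a product
of integer powers of $\alpha$ and $e^{2\ell(a)}$.
Hence $\alpha^{1/q}$ has bounded degree, and its height is at most that of
$\alpha$. By Northcott's theorem, only finitely many $q$ occur.
Thus all lengths lie in a discrete subgroup of $\RR$, which is impossible
\cite{kim}. Therefore there are $a_1,a_2\in\Gamma$ that satisfy (a).
We may assume that they are not proper powers.

The group $\langle a_i\rangle$ is both the centralizer of $a_i$ and the
stabilizer of its axis.
The elements $b\notin\langle a_i\rangle$ that move this axis to a line crossing
it form finitely many double cosets of $\langle a_i\rangle$.
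Choose a finite quotient of $\Gamma$ in which $a_i$ does not commute with any of
their representatives.
Let $\Gamma_i$ be the preimage of the centralizer of $a_i$ in this quotient.
It contains $a_i$ and misses all these double cosets, which gives (b).

Finally, $\Gamma_i$ has a nonabelian quotient that is a finite $2$-group.
So it maps onto $(\ZZ/2)^2$, and (c) follows.
\qed

\medskip

We will use superrigidity in the following form.
Let $\Gamma$ be a cocompact lattice in $\Sp(2,1)$.
\emph{Every representation $\Gamma\to\GL_d(\RR)$ is the product of two commuting
representations, one of which extends continuously to $\Sp(2,1)$, while the
other has relatively compact image} \cite{corlette,FH}.
\emph{Every representation of $\Gamma$ over a non-archimedean local field has
relatively compact image} \cite{GS}.

The next lemma is a variant of the examples in \cite{CST}.

\begin{lemma}\label{lem:nonlinear}
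Let $\Pi$ be the amalgam of $\Gamma_1$ and $\Gamma_2$ that identifies $a_1$ and
$a_2$ with one element $a$.
Then, for any field $k$ and any homomorphism $\psi\colon\Pi\to\GL_d(k)$, the
matrix $\psi(a)$ has finite order.
\end{lemma}

\parit{Proof.}
First assume that $k$ is $\RR$ or $\mathbb C$.
Apply superrigidity to $\psi|_{\Gamma_i}$, regarded as a real representation.
It expresses $\psi(a)$ as a product of three commuting matrices.
Two of them lie in compact groups, and the third is diagonalizable with
eigenvalues in $\exp(\ZZ\,\ell(a_i))$.
Hence $\psi(a)$ is diagonalizable over $\mathbb C$, and each of its eigenvalues
$\mu$ satisfies
\[
\log|\mu|\in\ZZ\,\ell(a_1)\cap\ZZ\,\ell(a_2)=\{0\}.
\]

In general, we may assume that $k$ is finitely generated and contains the
eigenvalues of $\psi(a)$.
Suppose that one of them, say $\mu$, is not a root of unity.
Then $k$ embeds in a local field in which $|\mu|\ne1$ \cite[Lemma 4.1]{tits}.
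We have just excluded archimedean fields, and the other ones are excluded by
superrigidity. So all eigenvalues are roots of unity, and a power of $\psi(a)$
is unipotent.

In positive characteristic, a unipotent matrix has finite order.
In characteristic zero, $k$ embeds in $\mathbb C$, so $\psi(a)$ is
diagonalizable, and its unipotent power is the identity.
\qed

\section{A closed manifold}\label{sec:closed}

The following statement is the relative form of Riemannian hyperbolization.
It is established in \cite{ontaneda}, in the course of the proof of Theorem~A,
where the manifold $V$ is attached to a cusp; see also the discussion in
\cite{belegradek-ends}.

\begin{theorem}[Ontaneda]\label{thm:ontaneda}
Let $(N,h)$ be a closed Riemannian manifold that bounds a compact smooth
manifold. Assume that the Whitehead group of $\pi_1N$ vanishes.
Then, for arbitrarily large $b$, there is a compact negatively curved manifold
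$V$ whose boundary has a collar isometric to
\[
\bigl([b,b+1]\times N,\ ds^2+e^{2s}h\bigr),
\]
with $\partial V=\{b\}\times N$.
\end{theorem}

Recall that \emph{the Whitehead group of a torsion-free hyperbolic group
vanishes} \cite{BLR}.

\begin{lemma}\label{lem:close}
Let $W$ be a compact negatively curved manifold with connected strictly convex
boundary. Assume that $\pi_1\partial W$ is torsion-free and hyperbolic.
Then $W$ embeds in a closed negatively curved manifold $M$ of the same
dimension so that $\pi_1W\to\pi_1M$ is injective.
\end{lemma}

\parit{Proof.}
Extend the metric $g$ of $W$ to an outer collar $[0,\delta]\times\partial W$,
where it has the form $dt^2+h_t$.
For small $\delta$, the curvature is still negative, and the function $t$ is
convex on the collar.

Let $w$ be a smooth concave function of $t$ that extends by $1$ to $W$ and equals
$\tfrac2\delta(\delta-t)$ near $t=\delta$.
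Then $w$ is nonincreasing in $t$, so $\Hess w\le0$.
On the set $t<\delta$, the curvature of the metric $g/w^2$ on a plane with
$g$-orthonormal basis $e_1,e_2$ is
\[
w^2K_g+w\,\bigl(\Hess w(e_1,e_1)+\Hess w(e_2,e_2)\bigr)-|\nabla w|^2<0 .
\]
Multiply this metric by $4/\delta^2$, and set $s=-\log(\delta-t)$.
For large $s$, it takes the form
\[
ds^2+e^{2s}h_{\delta-e^{-s}} .
\]

On an interval $[s_0,s_0+1]$, use a cut-off function to replace the term $e^{-s}$
in the subscript by $0$.
The resulting metrics on $\partial W$ stay in a compact family, and their first
two derivatives in $s$ tend to zero as $s_0\to\infty$.
So the curvature on $\{s\ge s_0\}$ tends uniformly to $-1$.
For large $s_0$, we get a negatively curved metric that equals
$ds^2+e^{2s}h_\delta$ for $s\ge s_0+1$.

Apply Theorem~\ref{thm:ontaneda} to $(\partial W,h_\delta)$ with $b>s_0+1$.
Cut our manifold at $s=b$ and attach $V$.
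This produces a closed negatively curved manifold $M$ that contains a rescaled
copy of $W$.
Since $\partial W$ is convex, every nontrivial element of $\pi_1W$ is represented
by a nonconstant geodesic loop.
By the Hadamard--Cartan theorem, such a loop is not contractible in $M$.
\qed

\parit{Proof of \ref{thm:main}.}
Take $\Gamma_i$ and $a_i$ from Lemma~\ref{lem:pair}.
Let $Q_i$ be the corresponding closed $8$-manifolds; they are orientable, since
$\Sp(2,1)$ is connected.
By (b), each $a_i$ gives a simple closed geodesic $c_i\subset Q_i$.
By (c), there is a nontrivial line bundle $L_i$ over $Q_i$ that is trivial along
$c_i$.

The construction in Section~\ref{sec:tripod} produces a compact negatively curved
$9$-manifold $W$ with connected strictly convex boundary and $\pi_1W=\Pi$.
By \eqref{eq:boundary}, the group $\pi_1\partial W$ is an amalgam of two
torsion-free hyperbolic groups over maximal cyclic subgroups.
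Hence it is torsion-free and hyperbolic \cite{BF}.

By Lemma~\ref{lem:close}, the group $\Pi$ embeds in the fundamental group of a
closed negatively curved $9$-manifold $M$.
The element $a\in\Pi$ has infinite order.
By Lemma~\ref{lem:nonlinear}, every linear representation of $\pi_1M$ kills a
nontrivial power of $a$.
\qed

\appendix
\section*{Appendix: Higher dimensions}
\stepcounter{section}

The manifold constructed above contains a one-sided hypersurface.
This makes it possible to raise the dimension one step at a time.

\begin{theorem}\label{thm:all}
For every $n\ge9$, there is a closed orientable negatively curved $n$-manifold
whose fundamental group does not embed in $\GL_d(R)$ for any $d$ and any
commutative ring~$R$.
\end{theorem}

\parit{Proof of \ref{thm:all}.}
We construct closed negatively curved $n$-manifolds $M_n$ such that $\pi_1M_n$
contains $\Pi$, and $M_n$ contains a closed one-sided hypersurface.
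The manifold $M_9=M$ from Section~\ref{sec:closed} has these properties; its
hypersurface is $Q_1$.

Suppose that $(M_n,g)$ is given.
The line bundle dual to its one-sided hypersurface is nontrivial.
Let $W$ be the associated bundle of intervals $|y|\le1$, with the metric
$dy^2+\cosh^2\!y\cdot g$.
It is negatively curved, and its boundary is a strictly convex connected double
cover of $M_n$.
Lemma~\ref{lem:close} provides $M_{n+1}$, which contains $M_n$ as a
$\pi_1$-injective one-sided hypersurface.

Assume that $\pi_1M_n$ embeds in $\GL_d(R)$.
We may suppose that $R$ is finitely generated.
Then its nilradical $I$ is a nilpotent ideal, and $R/I$ embeds in a finite
product of fields.
By Lemma~\ref{lem:nonlinear}, a nontrivial power of $a$ lies in the kernel of
$\pi_1M_n\to\GL_d(R/I)$.
So this kernel is an infinite nilpotent normal subgroup, which a non-elementary
hyperbolic group cannot have.

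Finally, a faithful representation of a subgroup of finite index induces a
faithful representation of the whole group.
So, if $M_n$ is not orientable, we may pass to its orientable double cover.
\qed

\end{document}
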